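\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sn}{\mathbb{S}^{n-1}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\nn}{\mathcal{N}}
\newcommand{\stm}[2]{\bigskip\noindent{\sc #1} {\it #2}\bigskip}
\newcommand{\prf}[1]{\noindent{\it #1.}\ }
\newcommand{\eop}{\ \rule{6pt}{6pt}\bigskip}

\begin{document}

\begin{center}
{\Large\bf Non-integrability and polynomial mixing\\ of dispersing billiard flows with corners}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\it Abstract.} We consider billiard flows in compact domains of $\R^n$ or of a flat torus, bounded by strictly convex real-analytic bodies which are allowed to overlap. Assuming only that there are no cusps and that the horizon is finite, we prove that correlations of H\"older functions decay at a polynomial rate. No condition is imposed on the dimension or on the complexity of the singularities. The proof rests on a Poincar\'e type inequality derived from the non-integrability of the contact distribution.

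\section{Introduction}

The billiard flow outside convex bodies is a contact flow, and the non-integrability of its contact distribution is a basic mechanism of its mixing. For open billiards in $\R^n$, Stoyanov \cite{St2} made this quantitative. Under a pinching condition he obtained Dolgopyat type estimates and exponential decay of correlations, and he remarked that he knew no other result of this kind for billiard flows in dimension greater than two. His no-eclipse condition keeps the non-wandering set away from all singularities. In a compact table the singularities cannot be avoided. In a bounded domain of $\R^n$ with concave walls they even include discontinuities of the flow, since the walls have to meet. Here we obtain a rate of mixing for such flows in every dimension.

Let $n\geq 2$ and let $\{K_i\}$ be a locally finite family of distinct compact convex bodies in $\R^n$, with real-analytic boundaries and positive definite second fundamental forms. The bodies may intersect. We treat two situations. In the first, the family is finite and $\Omega$ is the closure of a bounded component of $\R^n\setminus\bigcup K_i$. In the second, the family is invariant under a lattice and $\Omega$ is the closure of a component of the complement of the bodies in the quotient torus $\T^n$. Let $\nu_i$ be the outward unit normal of $K_i$. We assume:

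\medskip\noindent
(C) (no cusps) {\it for every $q\in\partial\Omega$ there is $w\in \R^n$ such that $\la w,\nu_i(q)\ra>0$ for all $K_i$ containing $q$;}

\medskip\noindent
(F) (finite horizon) {\it there is $t_0\geq1$ such that $\Omega$ contains no straight segment of length $t_0$.}

\medskip\noindent
For bounded domains in $\R^n$ condition (F) is automatic. Let $\phi_t$ be the billiard flow on $M=\Omega\times\sn$ and $m$ the normalized Liouville measure. Denote by $\|\cdot\|_\beta$ the norm in the H\"older space $C^\beta(M)$.

\stm{Theorem 1.1.}{Assume {\rm (C)} and {\rm (F)}. For every $\beta\in(0,1]$ there exist $C,\gamma>0$ such that
$$\Big|\int f\cdot (g\circ\phi_t)\,dm-\int f\,dm\int g\,dm\Big|\leq C\,t^{-\gamma}\,\|f\|_\beta\,\|g\|_\beta$$
for all $f,g\in C^\beta(M)$ and all $t\geq1$.}

The main case is that of overlapping bodies in dimension $n\geq3$, which includes every bounded table in $\R^n$ of the above kind. We know of no earlier rate of mixing for any such table. For algebraic walls, the theory of local ergodicity is due to Sinai and Chernov \cite{SC} and to B\'alint, Chernov, Sz\'asz and T\'oth \cite{BCST1}. The closest quantitative result is that of B\'alint and T\'oth \cite{BT1}. It gives exponential mixing of the collision map for {\it disjoint} scatterers, provided the complexity (the number of smooth branches of the dynamics meeting at a point) grows slowly enough. The complexity can grow exponentially \cite{BT2}; see \cite{Sz} and \cite{Ex} for the status of this hypothesis. In the plane much more is known, and we recall some of it in Sect.~6.

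One expects exponential decay in Theorem 1.1, and we do not prove this. Our exponent $\gamma$ comes from \L ojasiewicz inequalities and is not explicit.

The theorem also says something about open billiards without the no-eclipse condition.

\stm{Corollary 1.2.}{Let $K\subset\R^n$ be a finite union of bodies as above, contained in a ball $B$. Let $\Omega$ be the closure of the unbounded component of $\R^n\setminus K$, and assume {\rm (C)}. Then for some $\gamma>0$ the set of $x\in(\Omega\cap B)\times\sn$ whose trajectories stay in $B$ during $[0,t]$ has Liouville measure $O(t^{-\gamma})$.}

The proof uses neither invariant manifolds nor a growth lemma. We show that a bounded function which stays regular at a small scale $\rho$ for a time of order $\log(1/\rho)$ must be nearly constant (Proposition 3.2). This is a quantitative form of Hopf's argument. As in \cite{SC}, the point is that the singularities cause an error $o(\ep)$ at scale $\ep$. We obtain the error $O(\ep^{1+\gamma})$ by working with a {\it fixed} number of collisions. The complexity then affects only the constant in the error and the exponent $\gamma$, and it never has to be compared with the rate of expansion.

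Section 2 collects the geometric facts we need. Section 3 derives the Poincar\'e type inequality from Lemma 3.1, which is proved in Sect.~4. Section 5 shows that oscillations created by the flow in the past have almost no effect on correlations with the future. Theorem 1.1 and Corollary 1.2 are proved in Sect.~6.

\section{Preliminaries}

\subsection{Basic definitions}

A bounded table can be repeated with a large period, so we assume $\Omega\subset\T^n$. Formulas involving nearby points are written in the lift, and $|x-y|$ is the distance in $\R^{2n}$. Put $D=\dim M=2n-1$ and $d(x)=\min\{1,\dist(q,\partial\Omega)\}$ for $x=(q,v)$. A piece of trajectory is {\it regular} if each of its contacts with $\partial\Omega$ is a transversal collision at a point belonging to only one body. At a collision, $\varphi$ is the angle between the outgoing velocity and the normal.

\stm{Lemma 2.1.}{There exist $N_0,c_*,d_0>0$ and a compact connected set $M_0\subset\Int M$ with non-empty interior such that every regular piece of trajectory of duration $t_0$ has at most $N_0$ collisions, has a collision with $\cos\varphi\geq c_*$, and spends time at least $d_0$ in $M_0$.}

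\prf{Proof} By (C), the bodies through a point of $\partial\Omega$ have a common interior point. Hence, locally, the distance to the intersection of some of them is at most a constant times the largest of the distances to these bodies. This is the non-degeneracy condition of Burago, Ferleger and Kononenko \cite{BFK}. By their theorem, every point has a neighbourhood in which a trajectory can have only a bounded number of collisions. Compactness gives $N_0$.

By (F) and compactness, for some $h>0$ no segment of length $t_0$ stays within distance $h$ of $\Omega$. A collision changes the velocity by a vector of length $2\cos\varphi$, so we can take $c_*=h/(2N_0t_0)$.

Finally, the piece contains a straight segment of length $t_0/(N_0+1)$. A line meets each $\partial K_i$ in at most two points. By compactness again, every such segment in $\Omega$ contains a point at distance at least $2d_0$ from $\partial\Omega$, for some $d_0\in(0,1/2)$. Take for $M_0$ a suitable connected set containing $\{d\geq d_0\}$.
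\eop

Fix an open set $U\supset M_0$ and a compact subanalytic set $M_1\subset\Int M$ with $\overline U\subset\Int M_1$.

In $\Int M$ the flow is generated by $X=(v,0)$. A tangent vector $\zeta=(\xi,\eta)$ at $(q,v)$ is {\it horizontal} if $\xi,\eta\perp v$. The horizontal spaces form the contact distribution, and $d\phi_t$ preserves them together with the standard symplectic form $d\alpha$ on them. We recall Sinai's formulas (see \cite{BCST2} or \cite[Sect.~5]{St2}). During free flight $\dot\xi=\eta$ and $\dot\eta=0$. At a collision both vectors are reflected, and then $\Theta\xi$ is added to $\eta$, where $\Theta$ is symmetric and $\Theta\geq 2\kappa_{\min}\cos\varphi$. Here $\kappa_{\min}$ is the least principal curvature of the bodies. Thus the form
$$Q(\zeta)=\la\xi,\eta\ra$$
is non-decreasing in time (cf.\ \cite{LW}). Writing $Q_t=Q(d\phi_t\zeta)$, its increment over a time interval is $\int|\eta|^2dt+\sum\la\Theta\xi,\xi\ra$.

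\stm{Lemma 2.2.}{There are $c_0>0$ and $\lambda_0>1$ such that, along regular trajectories and for horizontal $\zeta$ at $x\in\Int M$,
\begin{equation}
\min\{Q_{t_0}-Q_0,\ Q_0-Q_{-t_0}\}\geq c_0\,d(x)\,|\zeta|^2 .
\end{equation}
Moreover, $Q_s\geq0$ implies $Q_{s+t_0}\geq\lambda_0Q_s$, and $Q_s\leq0$ implies $Q_{s-t_0}\leq\lambda_0Q_s$.}

\prf{Proof} Let $I$ be the increment of $Q$ over an interval of length $t_0$. At a collision with $\cos\varphi\geq c_*$ we have $|\xi|^2\leq CI$. Over the whole interval $|\xi|$ varies by at most $\int|\eta|\,dt\leq\sqrt{t_0I}$. So $|\xi|^2\leq CI$ throughout. If the interval starts or ends at $x$, it contains a free flight of length $d(x)$ adjacent to $x$, whence $d(x)|\eta|^2\leq I$ at $x$. This gives (2.1). At some moment of the interval $|\eta|^2\leq I/t_0$, so that $|Q|\leq CI$ at this moment. Hence $|Q|\leq(C+1)I$ at both ends, which gives the remaining claims.
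\eop

Let $R^+_N\subset\Int M$ be the open set of points whose forward trajectory is regular up to and including the $N$th collision, and let $S^+_N=\Int M\setminus R^+_N$. For $x\in R_N^+$ let $E^+_N(x)$ be the space of horizontal vectors for which $\xi=0$ at the $N$th collision. This is a Lagrangian subspace of the horizontal space, and it depends analytically on $x$. Define $R_N^-$, $S_N^-$, $E_N^-$ in the same way for negative times.

On $E_N^+$ we have $Q_s\leq0$ up to the $N$th collision. So for $N>N_0$ and $x\in M_1$, Lemma 2.2 gives
\begin{equation}
\mp Q(\zeta)\geq c\,|\zeta|^2\quad,\quad \zeta\in E_N^\pm(x).
\end{equation}
In particular, $E_N^+$ and $E_N^-$ are uniformly transversal. Suppose that $s\geq t_0$ precedes the $N$th collision and $\phi_{\pm s}x\in M_1$. Applying the lemma from $\phi_{\pm s}x$ back to $x$, we get
\begin{equation}
|d\phi_{\pm s}\zeta|\leq C\lambda^{-s}|\zeta|\quad,\quad\zeta\in E^\pm_N(x).
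\end{equation}
The constants $c$, $C$ and $\lambda>1$ do not depend on $N$.

\subsection{Singularities}

We call a set or a function {\it definable} if it is globally subanalytic. We use the following standard facts; see \cite{DM} for the first two and \cite{YC} for the third. By convention $\dist(x,\emptyset)=1$.

\medskip\noindent
(S1) Sets described by first order formulas in terms of definable sets are definable. A definable set $Z$ is a finite union of analytic manifolds, and $\dim(\overline Z\setminus Z)<\dim Z$ if $Z\neq\emptyset$.

\medskip\noindent
(S2) A definable function of $\delta\in(0,1)$ is $O(\delta^{-L})$ as $\delta\to0$, for some $L$. Consequently, on a compact definable set, a definable function which is locally bounded off a closed definable subset $Z$ is $O(\dist(x,Z)^{-L})$. Also, for closed definable subsets $Z_1,Z_2$,
$$\dist(x,Z_1\cap Z_2)\leq C\,(\dist(x,Z_1)+\dist(x,Z_2))^{1/L}.$$

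\noindent
(S3) If $Z$ is bounded and definable and $\dim Z\leq e$, then for $0<\ep\leq\delta$ the part of $Z$ in any ball of radius $\delta$ can be covered by $C(\delta/\ep)^e$ balls of radius $\ep$.

\medskip
It follows from (S3) that, for bounded definable sets $Z,\nn\subset M$ with $\dim Z\leq D-1$ and $\dim\nn\leq D-2$,
\begin{equation}
m\{x:\dist(x,Z)\leq\ep,\ \dist(x,\nn)\leq\delta\}\leq C\ep\,\delta\quad,\quad 0<\ep\leq\delta .
\end{equation}
For fixed $N$, the sets $S_N^\pm$, the spaces $E_N^\pm$ and the flow up to the $N$th collision are definable. Only finitely many bodies are involved, by (F).

\stm{Lemma 2.3.}{We have $\dim S_N^\pm\leq D-1$. Outside a definable subset of dimension at most $D-2$, the set $S^\pm_N$ is an analytic hypersurface whose unit normal ${\bf n}$ in $M$ is horizontal and satisfies $\pm Q({\bf n})>0$. In particular, $\dim(S_N^+\cap S_N^-)\leq D-2$.}

\prf{Proof} Let $x\in S_N^+$ and let $p$ be the first irregular point of its trajectory. The line carrying the flight which arrives at $p$ is an analytic function of the initial point near $x$. This function is a submersion onto the $(2n-2)$-dimensional space of lines, and it is constant along the flow. The line is either tangent to a body at $p$, or $p$ lies in some $\partial K_i\cap\partial K_j$ with $i\neq j$.

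The latter set has dimension at most $n-2$; divide it into analytic manifolds. The lines meeting one of these manifolds of dimension less than $n-2$, or tangent to one of them, form a set of codimension at least two. In all other cases our line lies on a local analytic hypersurface of lines, consisting of the lines tangent to the body, or of the lines crossing the manifold. The tangent space of this hypersurface is given by $\la\xi,e\ra=0$ at $p$, for some unit vector $e\perp v$. It is the symplectic complement of the vector with $\xi=0$ and $\eta=e$ at $p$.

Transport this vector back to $x$, obtaining $\zeta=(\xi,\eta)$. Since $Q=0$ at $p$, we have $Q(\zeta)<0$. The normal of the corresponding hypersurface through $x$ is proportional to $J\zeta=(\eta,-\xi)$, and $Q(J\zeta)=-Q(\zeta)>0$.

So $S_N^+$ is covered by countably many hypersurfaces with the stated property and countably many manifolds of smaller dimension. The points of $S^+_N$ at which the property fails form a definable set. By Baire's theorem this set contains no manifold of dimension $D-1$. The case of $S_N^-$ follows by reversing time, which changes the sign of $Q$. The two sets cannot share an open piece of a hypersurface, because of the signs.
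\eop

\subsection{An example}

Take the eight balls of radius $r\in(1/\sqrt2,\sqrt3/2)$ centred at the vertices of the cube $[-1/2,1/2]^3$. They enclose a bounded table $\Omega$ around the origin. At a point $q\in\partial\Omega$ lying on the sphere with centre $z$ we have $\la -q,q-z\ra=\sum_i|q_i|(1/2-|q_i|)>0$. So (C) holds with $w=-q$, including at the six vertices where four walls meet, and Theorem 1.1 applies.

\section{Non-integrability and a Poincar\'e type inequality}

For nearby points $x=(q,v)$ and $y=(q',v')$ in $\Int M$ put $a(x,y)=\la v+v',q'-q\ra$. For small $r$ set
$$B(x,r)=\{y:\ |x-y|\leq r,\ |a(x,y)|\leq r^{3/2}\}.$$
These balls are flattened in the direction of the flow, and their measure is comparable to $r^{D+1/2}$. If $x$ and $y$ are joined by a horizontal curve of length $\ell$, then $\int\la v,dq\ra=0$ along the curve, and so
\begin{equation}
|a(x,y)|\leq\ell^2 .
\end{equation}
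Also $|a(x,z)-a(x,y)-a(y,z)|\leq|x-y|\,|y-z|$. Hence $y\in B(x,r)$ implies $B(x,r)\subset B(y,2r)$.

For a bounded function $u$ let $O_ru(x)$ be the average of $|u(x)-u(y)|$ over $y\in B(x,r)$. Averaging $|u(x)-u(z)|+|u(z)-u(y)|$ over $z\in B(x,r)$, we obtain a pointwise inequality of the kind introduced by Haj\l asz \cite{Ha}:
\begin{equation}
|u(x)-u(y)|\leq C\,(O_{2r}u(x)+O_{2r}u(y))\quad,\quad y\in B(x,r).
\end{equation}
Put $U_r=\{x\in U:\dist(x,\partial U)>\sqrt r\}$ and define
$$\omega(u,r)=\int_{U_r}O_ru\,dm\quad,\quad
\omega_0(u,r)=r^{-D}\iint_{x,y\in U,\,|x-y|\leq r}|u(x)-u(y)|\,dm\,dm .$$
We say that $u$ is {\it $\Lambda$-Lipschitz along the flow} if $|u\circ\phi_s-u|\leq\Lambda|s|$ for all $s$. For such $u$, replacing $y$ by $\phi_sy$ and averaging over $0\leq s\leq r/2$ gives
\begin{equation}
\omega(u,r/2)\leq C\,\omega_0(u,r)+C\Lambda r .
\end{equation}

For $h\in\R^{2n}$ let $Y_h(x)$ be the orthogonal projection of $h$ to the horizontal space at $x$, and let $\Phi_h$ be the time-one map of the vector field $Y_h$. The map $(h,s)\mapsto\phi_s\Phi_hx$ is a submersion near $0$. If $(h,s)$ is uniformly distributed in $\{|h|\leq2\ep,\ |s|\leq2\ep^{3/2}\}$, its image has density at least $c/m(B(x,\ep))$ on $B(x,\ep)$. Thus
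\begin{equation}
\omega(u,\ep)\leq C\sup_{|h|\leq2\ep}\int_{U_\ep}|u\circ\Phi_h-u|\,dm+C\Lambda\ep^{3/2}.
\end{equation}

The next lemma is the central step, and we prove it in Sect.~4. Its essential features are that $C_0$ does not depend on $A$ and that the error is $o(\ep)$.

\stm{Lemma 3.1.}{There is $C_0\geq1$ with the following property. For every $A\geq2$ there exist $\tau,\gamma,C,\ep_0>0$ such that, if $|u|\leq1$, $u$ is $\Lambda$-Lipschitz along the flow and $0<\ep\leq\ep_0$, then
$$\omega(u,\ep)\leq C_0\sup_{|s|\leq\tau}\omega(u\circ\phi_s,\ep/A)+C\,(\ep^{1+\gamma}+\Lambda\ep^{3/2}).$$}

\stm{Proposition 3.2.}{For every $\theta>0$ there exist $\gamma,C>0$ such that, if $|u|\leq1$, $u$ is $\Lambda$-Lipschitz along the flow and $0<\rho\leq\ep\leq1/C$, then
$$\Big\|u-\int u\,dm\Big\|_{L^1}\leq C\,(\ep^\gamma+\Lambda\ep^{1/2})+\frac{C}{\ep\,\rho^{\theta}}\Big(\Lambda\rho+\sup_{|s|\leq C\log(1/\rho)}\omega_0(u\circ\phi_s,\rho)\Big).$$}

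\prf{Proof} Let $\Delta$ denote the right-hand side without the two outer constants $C$. Choose $A\geq2C_0$ with $A^\theta\geq C_0$. Decreasing $\ep$ by a bounded factor, we may assume $\ep=A^k\rho/2$ with $k\geq0$. Apply Lemma 3.1 $k$ times and then (3.3). The errors form a geometric series because $C_0\leq A/2$, and $C_0^k\leq\rho^{-\theta}$. Hence, for $u_s=u\circ\phi_{-s}$,
$$\omega(u_s,\ep)\leq C\ep\,\Delta\quad,\quad 0\leq s\leq t_0 .$$
Let $U'$ be a neighbourhood of $M_0$ with closure in $U$, and let $h_0>0$ be small. For $|h|\leq h_0$ write $\Phi_h=(\Phi_{h/j})^j$ with $j=\lceil1/\ep\rceil$. Each step takes $x$ into $B(x,\ep/2)$, and the iterates have bounded Jacobians. So (3.2) gives
\begin{equation}
\int_{U'}|u_s\circ\Phi_h-u_s|\,dm\leq C\Delta\quad,\quad |h|\leq h_0 .
\end{equation}

We now use non-integrability. Let $Y_1,\dots,Y_{2n}$ be the fields corresponding to the standard basis of $\R^{2n}$. They span the horizontal spaces, and a direct computation gives
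$$\sum_{i=1}^n[Y_{n+i},Y_i]=-(n-1)X .$$
By Chow's theorem (see \cite{Su}), for each $x_0\in M_0$ there is a finite composition $\Psi_{\bf t}$ of flows of the $Y_i$ with the following property. At some arbitrarily small vector of times ${\bf t}^0$, the map ${\bf t}\mapsto\Psi_{\bf t}x_0$ is a submersion and takes the value $x_0$. By (3.5), the integral of $|u_s\circ\Psi_{\bf t}-u_s|$ over a neighbourhood of $x_0$ is at most $C\Delta$. Integrating over ${\bf t}$ near ${\bf t}^0$, we find a ball $V$ about $x_0$, independent of $u$, with
$$\int_V\int_V|u_s(x)-u_s(y)|\,dm\,dm\leq C\Delta .$$
Since $M_0$ is compact and connected, there are numbers $c(s)$ such that $\int_{M_0}|u_s-c(s)|\,dm\leq C\Delta$.

For small $s'$ the measure of $M_0\cap\phi_{s'}M_0$ is bounded below, so $|c(s+s')-c(s)|\leq C\Delta$. Thus we can replace $c(s)$ by $c(0)$ for all $s\in[0,t_0]$. By Lemma 2.1 and the invariance of $m$,
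$$d_0\int_M|u-c(0)|\,dm\leq\int_0^{t_0}\!\!\int_{M_0}|u_s-c(0)|\,dm\,ds\leq C\Delta .$$
The proposition follows.
\eop

\section{Proof of Lemma 3.1}

In this section a constant is {\it universal} if it depends neither on $A$ nor on $N$, and $\ep$ is small in terms of $A$. Set
$$r=\frac{\ep}{2A}\quad,\quad A_1=C_1A\quad,\quad A_2=C_2A_1,$$
where the large universal constants $C_1,C_2$ are specified below. Choose $t\geq t_0$ so that the factor $C\lambda^{-t}$ in (2.3) is at most $1/(2AA_2)$, and put $\tau=t+t_0$. Then choose $N$ so that $N$ collisions always take longer than $\tau$. We omit the index $N$ and write $S=S^+\cup S^-$.

All points considered at time zero lie within distance $CA_2\ep$ of $U_\ep$, and therefore in $U_{2r}$. All maps used are non-singular, so null sets can be ignored.

\medskip\noindent
{\it Step 1. Linked points.} Let $G_s$ be the function $O_{2r}(u\circ\phi_{-s})$ on $U_{2r}$, extended by zero, and put
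$$G=G_0+\int_{t\leq|s|\leq\tau}G_s\circ\phi_s\,ds .$$
By the invariance of $m$,
\begin{equation}
\int G\,dm\leq(1+2t_0)\sup_{|s|\leq\tau}\omega(u\circ\phi_s,\ep/A).
\end{equation}
Call $x$ and $y$ {\it linked} if $|u(x)-u(y)|\leq C(G(x)+G(y))$ with a universal $C$. This holds in two cases:

\medskip
(i) $y\in B(x,r)$;

(ii) $x$ and $y$ are the ends of a curve of length at most $A_2\ep$ which lies in $R^+$ and is tangent to $E^+$, or lies in $R^-$ and is tangent to $E^-$.

\medskip\noindent
Case (i) is (3.2). In case (ii), say for $E^+$, the times $s\in[t,\tau]$ with $\phi_sx\in M_0$ form a set of measure at least $d_0$. For such $s$, the map $\phi_s$ is smooth along the curve and satisfies (2.3) as long as the image stays in $U$. So the image is a horizontal curve of length at most $r$, and it does stay in $U_{2r}$. By (3.1), $\phi_sy\in B(\phi_sx,r)$. Apply (3.2) to $u\circ\phi_{-s}$ and average over these $s$.

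Fix $h$ with $|h|\leq2\ep$. By (3.4) and (4.1) it suffices to show that
\begin{equation}
\int_{U_\ep}|u\circ\Phi_h-u|\,dm\leq C\int G\,dm+C_A\,\ep^{1+\gamma},
\end{equation}
with $C$ universal. Here $C_A$ and $\gamma>0$ may depend on $A$.

\medskip\noindent
{\it Step 2. Tame points.} On $M_1\setminus S$ write $Y_h=P^+h+P^-h$ with $P^\pm h\in E^\pm$. The matrix functions $P^\pm$ are analytic and definable, and by (2.2) they are bounded by a universal constant. Call $x$ {\it tame} if the Euclidean ball of radius $C_3\ep$ about $x$ misses $S$ and $|\nabla P^\pm|\leq c_3/(A\ep)$ on this ball. Here $C_3$ is large and $c_3$ is small, both universal.

For tame $x$, let $x'$ be its image under the time-one map of $P^+h$, and $x''$ the image of $x'$ under the time-one map of $P^-h$. The pairs $x,x'$ and $x',x''$ are linked by (ii). Further,
$$|x''-\Phi_hx|\leq Cc_3\,\ep/A+C\ep^2\leq r ,$$
and these two points are joined by a horizontal curve of length $O(\ep)$. By (3.1) and (i) they are linked as well.

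On the tame set, the maps $x\mapsto x'$, $x\mapsto x''$ and $\Phi_h$ are injective, being compositions of flows. Their Jacobians are universally bounded above and below. Therefore
\begin{equation}
\int_{\rm tame}|u\circ\Phi_h-u|\,dm\leq C\int G\,dm .
\end{equation}

\medskip\noindent
{\it Step 3. Where the other points lie.} Cover $M_1$ by finitely many fixed definable charts. Let $Z\subset M_1$ be the union of $S\cap M_1$ and the boundaries of all the sets $\{\partial_i^2p>0\}$ and $\{\partial_i^2p<0\}$, where $p$ runs over the entries of $P^\pm$ in these charts. Then $Z$ is compact and definable, and $\dim Z\leq D-1$.

On a ball which misses $Z$, each $\partial_ip$ is monotone along lines in the $i$th direction. As $p$ is bounded, this gives
$$|\nabla P^\pm(x)|\leq C/\dist(x,Z)$$
with a universal $C$ (compare \cite{KP}). We can thus choose $C_1$ so that
\begin{equation}
\dist(x,Z)\geq A_1\ep\quad\Longrightarrow\quad x\mbox{ is tame}.
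\end{equation}
By (S2) we also have $|\nabla P^\pm|\leq C_A\dist(x,S)^{-L}$. So for some $b>0$ all points with $\dist(x,S)\geq\ep^b$ are tame.

Put $Z'=\overline{Z\setminus S}$. Let $\nn\subset M_1$ be the closure of the union of $Z'\cap S$, $S^+\cap S^-$ and the exceptional subsets in Lemma 2.3. By that lemma and (S1), $\dim\nn\leq D-2$. So by (2.4) the set
$$\mathcal E=\{x:\ \dist(x,Z)\leq A_1\ep,\ \dist(x,\nn)\leq\ep^\gamma\}$$
has measure at most $C_A\ep^{1+\gamma}$. Its contribution to (4.2) is therefore acceptable, for any small $\gamma>0$.

Let $x\in U_\ep\setminus\mathcal E$ be a point which is not tame. It lies within $A_1\ep$ of $Z$ and within $\ep^b$ of $S$. If it were within $A_1\ep$ of $Z'$, then (S2) would give $\dist(x,\nn)\leq C_A\ep^{b/L}$, which is impossible for small $\gamma$. So there is $z\in S$ with
$$|x-z|\leq A_1\ep\quad,\quad\dist(z,\nn)\geq\ep^\gamma/2 .$$
Assume that $z\in S^+$; the other case is symmetric. Near $z$ the set $Z$ coincides with the hypersurface $S^+$. Let ${\bf n}$ be its unit normal at $z$, and let $\Pi$ be the orthogonal projection of $\R^{2n}$ onto $E^-$.

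Since $E^-$ is Lagrangian, its orthogonal complement in the horizontal space is $JE^-$. There $Q\leq-c|\cdot|^2$ by (2.2), whereas $Q({\bf n})>0$. Hence $|\Pi(z){\bf n}|$ is universally bounded below. So for some standard basis vector $e$ of $\R^{2n}$ and a universal $c_4\in(0,1)$,
\begin{equation}
|\la\Pi(z)e,{\bf n}\ra|\geq c_4 .
\end{equation}
Take $C_2\geq12/c_4$. If $\gamma$ is small enough, then the ball of radius $\sqrt\ep$ about $z$ misses $S^-$, and on this ball
\begin{equation}
|\nabla\Pi|\leq\ep^{-1/2}\quad,\quad|\la y-z,{\bf n}\ra|\leq\frac{c_4}4\,|y-z|\ \mbox{ for all }y\in Z .
\end{equation}
Indeed, consider the distance from $z$ to $S^-$ and the largest radius for which the second inequality holds. Both are definable functions of $z\in S^+\setminus\nn$ which are locally bounded away from zero. By (S2) they are bounded below by a power of $\dist(z,\nn)$. Similarly, $|\nabla\Pi|$ is bounded by a negative power of the distance to $S^-$.

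\medskip\noindent
{\it Step 4. Moving away from a singularity.} We move $x$ and $\Phi_hx$ along $E^-$, which is not affected by the singularity in the future. Let $F$ be the time-one map of the vector field $A_2\ep\,\Pi e$. By (4.6),
$$Fx=x+A_2\ep\,\Pi(z)e+o(\ep).$$
Suppose that some $y\in Z$ satisfies $|y-Fx|\leq A_1\ep$. Then (4.5) gives
$$|\la y-z,{\bf n}\ra|\geq(c_4A_2-3A_1)\,\ep\quad,\quad|y-z|\leq(A_2+3A_1)\,\ep .$$
This contradicts (4.6), since $c_4A_2\geq12A_1$. So $Fx$ is tame by (4.4).

The pairs $x,Fx$ and $\Phi_hx,F\Phi_hx$ are linked by (ii). The points $F\Phi_hx$ and $\Phi_hFx$ are at distance $o(\ep)$ by (4.6), and they are joined by a horizontal curve of length $O(A_2\ep)$. So they are linked by (3.1) and (i). Consequently
\begin{align*}
|u(\Phi_hx)-u(x)|\leq{}&|u(\Phi_hFx)-u(Fx)|\\
&+C\big(G(x)+G(Fx)+G(\Phi_hx)+G(F\Phi_hx)+G(\Phi_hFx)\big).
\end{align*}
There are at most $4n$ possible maps $F$, corresponding to the choice of $e$ and of the direction of time. Each is injective and has Jacobian $1+o(1)$ at the points where it is used. Integrate the last inequality over the points $x\in U_\ep\setminus\mathcal E$ which are not tame, and use (4.3) for the first term. This proves (4.2), and hence the lemma.
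\eop

\section{Propagation of high frequencies}

Write $T_su=u\circ\phi_{-s}$. In this section $\|\cdot\|$ and $\la\cdot,\cdot\ra$ refer to $L^2(m)$, and functions on $M$ are extended by zero to the closed manifold $\T^n\times\sn$. We follow oscillations of $T_su$ backwards in time, as in the microlocal approach to hyperbolic dynamics \cite{FRS}. Neighbourhoods of the singularities are discarded using the bound on $\sup|u|$.

A covector $\vartheta$ is determined by the number $\vartheta_0=\vartheta(X)$ and the horizontal vector $\zeta$ such that $\vartheta=d\alpha(\zeta,\cdot)$ on the horizontal space. The flow preserves $\vartheta_0$ and acts on $\zeta$ by $d\phi_t$. We have $|\vartheta|^2=\vartheta_0^2+|\zeta|^2$, and we put $Q(\vartheta)=Q(\zeta)$.

Fix a quantization $\Op$ on $\T^n\times\sn$ which takes functions of $x$ to multiplication operators. Let $R$ be large and $a>0$ small. Below, $L$ denotes constants independent of $a$. Consider real symbols $\sigma$ which vanish for $|\vartheta|\leq R^{1-La}$ and whose seminorms in $S^0_{1,0}$, up to a sufficiently high fixed order, are $O(R^{La})$. As symbols of order one they have seminorms $O(R^{-1+La})$. The standard theorems of the pseudodifferential calculus, including the sharp G\aa rding inequality, involve only finitely many seminorms \cite[Sect.~18.1]{Ho}. They give the following statements, up to errors $O(R^{-1+La})$ in operator norm:

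\medskip\noindent
(P1) $\Op(\sigma)$ is self-adjoint and commutes with scalar operators of order zero whose seminorms are $O(R^{La})$.

\medskip\noindent
(P2) If $\sum\sigma_j^2\leq\sum\tilde\sigma_j^2$, with $O(R^{La})$ terms, then $\sum\Op(\sigma_j)^*\Op(\sigma_j)\leq\sum\Op(\tilde\sigma_j)^*\Op(\tilde\sigma_j)$.

\medskip\noindent
(P3) Conjugating $\Op(\sigma)$ by a measure preserving diffeomorphism transports $\sigma$ by the cotangent lift. Here the diffeomorphism need only be defined on an $R^{-La}$-neighbourhood of the projection of the support of $\sigma$, and its derivatives and those of its inverse must be $O(R^{La})$.

\medskip
We take $a$ so small that all these errors, even when summed over $O(R^{La})$ terms, are $O(R^{-1/2})$.

Let $\psi$ be a smooth function with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $\chi_R$ be a cut-off at scale $R^{-a}$, equal to $0$ where $d(x)\leq R^{-a}$ and to $1$ where $d(x)\geq2R^{-a}$. Define
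$$\sigma_R(x,\vartheta)=\chi_R(x)\,\psi\big(-Q(\vartheta)/R^2\big)\,\psi\big(-R^{2a}Q(\vartheta)/|\vartheta|^2\big).$$
This symbol is of the kind just described. Put $c_1=\frac12c_0\min_{M_1}d$. Call a symbol $\sigma$ {\it incoming at level $R$} if $|\sigma|\leq1$, its seminorms in $S^0_{1,0}$ are bounded independently of $R$, and it is supported in
$$\{x\in M_1,\ |\vartheta|\geq R,\ |\vartheta_0|\leq2|\zeta|,\ Q(\zeta)\leq c_1|\zeta|^2\}.$$

\stm{Lemma 5.1.}{There exist $\tau_1,a>0$ with the following property. Let $R$ be large, $s\in[\tau_1,2\tau_1]$ and $|u|\leq1$. If $\sigma=\sigma_R$, or $\sigma$ is incoming at level $R$, then
$$\|\Op(\sigma)T_su\|^2\leq\|\Op(\sigma_{2R})u\|^2+CR^{-a}.$$}

\prf{Proof} Let $(x,\vartheta)$ be in the support of $\sigma$, and let $(x',\vartheta')$ be its image under the lift of $\phi_{-s}$. Suppose that the trajectory between these points is regular and $d(x')\geq2R^{-a}$. We claim that
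\begin{equation}
\sigma_{2R}(x',\vartheta')=1
\end{equation}
if $\tau_1\geq2t_0$ is large enough, independently of $a$.

If $\sigma=\sigma_R$, Lemma 2.2 gives $-Q(\vartheta')\geq-8Q(\vartheta)$ for large $\tau_1$. If $\sigma$ is incoming, (2.1) shows that $Q\leq-c_1|\zeta|^2$ at time $-t_0$, and so $-Q(\vartheta')\geq8|\vartheta|^2$ for large $\tau_1$. In both cases
$$-Q(\vartheta')\geq8R^2\quad,\quad\vartheta_0^2\leq-R^{2a}Q(\vartheta')/8 .$$
Moreover $Q\leq0$ at time $-s+t_0$. Applying (2.1) at $x'$ gives $c_0R^{-a}|\zeta'|^2\leq-Q(\vartheta')$. These three inequalities imply (5.1) for large $R$.

Fix $N$ so that $N$ collisions take longer than $2\tau_1$. Call $x$ {\it good} if its distance from $S_N^-\cup\partial M$ is at least $R^{-a}$ and $d(\phi_{-s}x)\geq3R^{-a}$. By (S3) and the invariance of $m$, the other points form a set of measure $O(R^{-a})$.

The good pairs $(x,s)$ form a compact set which depends definably on the number $R^{-a}$. So by (S2), on the ball of radius $R^{-La}$ about a good point, $\phi_{-s}$ is a diffeomorphism into $\{d\geq2R^{-a}\}$. Its derivatives and those of its inverse, up to any fixed order, are $O(R^{La})$.

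Take a partition of unity $\sum\chi_j^2=1$ subordinate to $O(R^{La})$ much smaller balls, with derivatives $O(R^{La})$. Call $j$ good if the support of $\chi_j$ contains a good point. By (P2),
$$\|\Op(\sigma)T_su\|^2\leq\sum_j\|\Op(\chi_j\sigma)T_su\|^2+O(R^{-1/2}).$$
The operator $\Op(\sigma)$ is uniformly bounded, again by (P2). So by (P1) the indices which are not good contribute at most
$$C\sum_{j\ {\rm not\ good}}\|\chi_jT_su\|^2+O(R^{-1/2})=O(R^{-a}).$$
For good $j$, (P3) replaces the $j$th term by $\|\Op(\tilde\sigma_j)u\|^2$, where $\tilde\sigma_j$ is $\chi_j\sigma$ transported by $\phi_{-s}$. The flow is injective, so (5.1) gives $\sum\tilde\sigma_j^2\leq\sigma_{2R}^2$. One more application of (P2) completes the proof.
\eop

Next we introduce an averaging operator at a small scale $\rho$. Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $U$ and supported in $\Int M_1$. Let $\psi_0\geq0$ be smooth, compactly supported and positive on $[0,1]$. Put
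$$k(x,y)=\chi(x)\chi(y)\,\rho^{-D}\psi_0\big(|x-y|^2/\rho^2\big)\quad,\quad Hu(x)=\int k(x,y)\,(u(x)-u(y))\,dm(y).$$
We take $\psi_0$ so small that $\int k(x,y)\,dm(y)\leq1/2$. Then $H$ is self-adjoint, $0\leq H\leq I$, and $I-H$ preserves integrals and does not increase $\sup|u|$. Since $2\la Hu,u\ra=\iint k(x,y)\,|u(x)-u(y)|^2\,dm\,dm$, we have
\begin{equation}
\|(I-H)u\|^2\leq\|u\|^2-\la Hu,u\ra\quad,\quad\omega_0(u,\rho)\leq C\la Hu,u\ra^{1/2}.
\end{equation}
Also, $H$ is a pseudodifferential operator of order zero with seminorms bounded uniformly in $\rho$, and $\|Hu\|\leq C\rho\|u\|_{H^1}$.

\stm{Lemma 5.2.}{There exist $\alpha_1\in(0,1/2]$ and $C>0$ with the following property. Let $f,g\in C^1_c(\Int M)$ be real-valued, with $C^1$ norms at most $1$. Let $j\geq0$, let $s,s_0,\dots,s_j\geq\tau_1$, and put
$$u=T_{s_j}(I-H)T_{s_{j-1}}\cdots(I-H)T_{s_0}f\quad,\quad w=T_{-s}g .$$
Then $|\la Hu,w\ra|\leq C\rho^{\alpha_1}$ for all small $\rho$.}

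\prf{Proof} Let $R=\rho^{-1/2}$ and let $\sigma$ be incoming at level $R$. Divide each $s_i$ into steps of length in $[\tau_1,2\tau_1]$ and apply Lemma 5.1 repeatedly, going back in time. Each step doubles the level. By (P1) and $\|I-H\|\leq1$, a factor $I-H$ met at level $R'$ adds only $O(R'^{-1/2})$ to the bound, and there is at most one such factor per step. At the end, $\|\Op(\sigma_{R'})f\|=O(R'^{-1/2})$ because $f$ is bounded in $H^1$. The errors form a geometric series, so
\begin{equation}
\|\Op(\sigma)u\|^2\leq CR^{-a},
\end{equation}
with $C$ independent of $j$ and of the $s_i$. Reversing time, we get the same bound for $w$ and for {\it outgoing} symbols, defined with $-Q$ in place of $Q$.

Let $\chi_1$ be a cut-off supported in $M_1$ and equal to $1$ near the support of $\chi$. Write $\chi_1=\sigma^{0}+\sigma^{1}+\sigma^{2}+\sigma^{3}$ with symbols of bounded seminorms. Here $\sigma^0$ is supported in $|\vartheta|\leq2R$, $\sigma^1$ is incoming and $\sigma^2$ is outgoing at level $R$, and $\sigma^3$ is supported in $\{|\vartheta|\geq R,\ |\vartheta_0|\geq|\zeta|\}$. Then $\la Hu,w\ra=\sum_i\la H\Op(\sigma^i)u,w\ra$.

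The term with $i=0$ is $O(\rho R)$, and the term with $i=1$ is $O(R^{-a/2})$ by (5.3). In the other two terms we move $\Op(\sigma^i)$ onto $w$, using (P1). The term with $i=2$ is then $O(R^{-a/2})$. Finally, $g$ vanishes near the collisions, so $w$ is Lipschitz along the flow, uniformly in $s$. Since $X$ is elliptic on the support of $\sigma^3$, we have $\|\Op(\sigma^3)w\|=O(R^{-1})$. The lemma follows with $\alpha_1=a/4$.
\eop

\section{Decay of correlations for dispersing billiard flows}

We now let the operator $I-H$ remove oscillations whenever they appear. Each removal costs a definite amount of $L^2$ norm, so the process has to stop. Arguments of this type are familiar from the study of diffusion in a flow \cite{CKRZ}. Lemma 5.2 allows us to return from the modified evolution to the true one.

\bigskip
\prf{Proof of Theorem 1.1} First let $f$ and $g$ be as in Lemma 5.2, and let $t$ be large. Apply Proposition 3.2 with $\theta=\alpha_1/16$, and denote its constants by $\gamma$ and $C'$. Put
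$$\rho=1/t\quad,\quad\kappa=\rho^{\alpha_1/2}\quad,\quad\ep=\rho^{\alpha_1/16}\quad,\quad\delta=\ep^{1/4}\quad,\quad\ell=C'\log(1/\rho).$$
Starting from $u_0=f$, define functions $u_j$ as follows. If there is a time
$$s_j\in I_\rho=[\tau_1,\ \tau_1+2\ell+2]\quad\mbox{with}\quad\la HT_{s_j}u_j,T_{s_j}u_j\ra\geq\kappa ,$$
set $u_{j+1}=(I-H)T_{s_j}u_j$. Otherwise stop. By (5.2) the process stops at some index $p\leq1/\kappa$. Put $r_j=s_0+\dots+s_{j-1}$. For large $t$ we have $r_p+\tau_1+\ell+1\leq t$.

By telescoping and Lemma 5.2,
\begin{equation}
\la T_tf,g\ra-\la T_{t-r_p}u_p,g\ra=\sum_{j<p}\la HT_{s_j}u_j,\,T_{r_{j+1}-t}\,g\ra=O(\rho^{\alpha_1}/\kappa)=O(\rho^{\alpha_1/2}).
\end{equation}
Since the process has stopped, (5.2) gives $\omega_0(T_su_p,\rho)\leq C\sqrt\kappa$ for all $s\in I_\rho$. Let $s_*=\tau_1+\ell+1$ and
$$u=\frac1\delta\int_0^\delta T_{s_*+s}\,u_p\,ds .$$
Then $|u|\leq1$, $\int u\,dm=\int f\,dm$, and $u$ is $(2/\delta)$-Lipschitz along the flow. Moreover $\omega_0(u\circ\phi_s,\rho)\leq C\sqrt\kappa$ for $|s|\leq\ell$. Proposition 3.2 now gives
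\begin{equation}
\Big\|u-\int f\,dm\Big\|_{L^1}\leq C\Big(\ep^\gamma+\ep^{1/4}+\rho^{-\alpha_1/8}\big(\rho/\delta+\rho^{\alpha_1/4}\big)\Big).
\end{equation}
The right-hand side is bounded by a positive power of $\rho$. Finally, $g$ is Lipschitz along the flow, so
\begin{equation}
\la T_{t-r_p}u_p,g\ra=\la u,\,T_{r_p+s_*-t}\,g\ra+O(\delta).
\end{equation}
Combining (6.1), (6.2) and (6.3), we find $\gamma_1>0$ such that
$$\Big|\la T_tf,g\ra-\int f\,dm\int g\,dm\Big|\leq C\,t^{-\gamma_1}\|f\|_{C^1}\|g\|_{C^1}$$
for all $f,g\in C_c^1(\Int M)$ and $t\geq1$.

Now let $\|f\|_\beta\leq1$. Smoothing $f$ and cutting it off near $\partial M$ at a scale $h$ produces a uniformly bounded $f_h\in C^1_c(\Int M)$ with $\|f_h\|_{C^1}\leq C/h$ and $\|f-f_h\|_{L^1}\leq Ch^\beta$. Do the same for $g$. The correlation of $f$ and $g$ is then $O(h^\beta+h^{-2}t^{-\gamma_1})$, and we take $h=t^{-\gamma_1/(2+\beta)}$.
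\eop

Integrating the estimate of Theorem 1.1, with $\gamma<1$, gives a rate in the ergodic theorem.

\stm{Corollary 6.1.}{Assume {\rm (C)} and {\rm (F)}. For every $\beta\in(0,1]$ there exist $C,\gamma>0$ such that
$$\int\Big|\frac1t\int_0^tg\circ\phi_s\,ds-\int g\,dm\Big|^2dm\leq C\,t^{-\gamma}\,\|g\|_\beta^2$$
for all $g\in C^\beta(M)$ and $t\geq1$.}

\prf{Proof of Corollary 1.2} Take a cube with the same centre as $B$ and containing $2B$. Add to $K$ the $2n$ balls of a very large radius which touch the cube from outside at the centres of its faces. The component of the new complement which contains $\Int(\Omega\cap B)$ is bounded. It satisfies (C), with $w$ directed towards the centre of the cube at points of the new walls. Let $g\geq0$ be a Lipschitz function on its phase space which vanishes over $B$ and has positive integral. The old and the new trajectories coincide as long as they stay in $B$, and the time average of $g$ along them is then zero. The claim follows from Corollary 6.1 and Chebyshev's inequality.
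\eop

For planar tables the known results are much stronger than Theorem 1.1. Exponential mixing of the collision map was proved by Young \cite{Y} and Chernov \cite{Ch}, and the complexity assumption needed in the presence of corners was removed by De Simoi and T\'oth \cite{DT}. For the flow, exponential mixing is due to Stoyanov \cite{St1} in the case of open billiards and to Baladi, Demers and Liverani \cite{BDL} in the case of disjoint scatterers with finite horizon. A recent account is given in \cite{DL}. The use of the contact form to obtain qualitative mixing properties is developed in \cite{KB}, and its quantitative use for Anosov flows in \cite{L}.

The method of this paper loses a power because the set $\mathcal E$ in Sect.~4 is estimated only by its measure. Exponential decay by this route would require control of the dynamics near points where several singularities meet. We leave this open for tables with corners in dimension $n\geq3$.

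\end{document}
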